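\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sS}{\mathsf S}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Period images of odd-dimensional hypersurfaces]
{A Liouville Theorem for Period Images\\ of Odd-Dimensional Hypersurfaces}
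\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every bounded holomorphic function on the monodromy
cover of the family of smooth hypersurfaces of odd dimension at least
three and degree at least thirteen is constant. The ambient space may
be any smooth projective variety. Thus Griffiths' conjecture on the
bounded realization of lifted period images fails for all these
families, although their monodromy groups are arithmetic symplectic
groups, as in the case of curves. The examples include the Calabi--Yau
hypersurfaces of every odd dimension at least eleven.
The proof rests on a boundary criterion. A single degeneration with
a suitable real structure forces local Carath\'eodory distances along
unipotent subgroups to grow more slowly than every iterated logarithm.
We construct such a degeneration from the quadratic twists of an
elliptic surface branched over a Harnack curve.
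\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth connected quasi-projective variety carrying a
polarized integral variation of Hodge structure, with period domain
$D$ and monodromy group $\Gamma$. Let $Z\to M$ be the connected
covering with deck group $\Gamma$. The period map lifts to a
holomorphic map $Z\to D$, whose image $I$ is the \emph{lifted period
image}.

Griffiths conjectured that $I$ can always be embedded in a bounded
domain of a complex Euclidean space
\cite[Conjecture~(10.1)]{Griffiths1970}. This holds for families of
curves, where $D$ is the Siegel space. Liu and Shen embed a
neighborhood of $I$ in a space of matrices, and record the boundedness
of these coordinates as open \cite[Theorem~1.2]{LiuShen}.

We study the direct generalization of the families of curves in a
linear system, namely hypersurfaces of odd dimension. In large degree
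their lifted period images have no nonconstant bounded holomorphic
function at all.

\subsection*{The Liouville theorem}

\begin{theorem}[Odd-dimensional hypersurfaces]\label{intro:main}
Let $n\ge3$ be odd, let $Y$ be a smooth connected complex projective
variety of dimension $n+1$, and let $\cO_Y(1)$ be very ample.
For $d\ge13$, let $M\subset H^0(Y,\cO_Y(d))$ be the space of sections
defining smooth hypersurfaces, and let $Z\to M$ be the covering
associated with the monodromy on their $n$th rational cohomology.
Then every bounded holomorphic function on $Z$ is constant.
\end{theorem}

\begin{corollary}\label{intro:griffiths}
For these families, the lifted period image $I$ is not a point, and
every bounded holomorphic map $I\to\C^m$ is constant. In particular,
Griffiths' conjecture fails, and every Hodge-grading realization of
$I$ in the sense of \cite[Theorem~1.2]{LiuShen} is unbounded.
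\end{corollary}

Indeed, a holomorphic function on $I$ pulls back to $Z$, and $I$
contains an orbit of the infinite group $\Gamma$, which acts properly
on $D$. For $Y=\mathbb P^{n+1}$ and $d=n+2$, the theorem shows that the
components of the Torelli space of Calabi--Yau hypersurfaces of odd
dimension $n\ge11$ have no nonconstant bounded holomorphic function.

\subsection*{A criterion at the boundary}

Let $S$ be the complement of a finite set of at least three points in
$\mathbb P^1$, and put $\pi=\pi_1(S)$. Let $\delta:S\to(0,1)$ be a
constant multiple of the spherical distance to the punctures. For an
integer $a\ge1$ put
\begin{equation}\label{intro:omega}
 \Omega=\{(\tau,t)\in S\times\C:0<|t|<\delta(\tau)^a\}.
\end{equation}
A holomorphic map $\Omega\to M$, restricted to $t>0$, induces a
homomorphism $\rho:\pi\to\Gamma$.

\begin{theorem}[Boundary criterion]\label{intro:criterion}
Suppose that the variation on $M$ has odd weight, that its rational
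fiber $V$ has dimension at least six, and that $\Gamma$ is an
arithmetic subgroup of $\Sp(V)$. Suppose there are a holomorphic map
$\Omega\to M$ and a $\rho(\pi)$-invariant decomposition
$V=V_1\oplus V_2$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The image $Q$ of $\pi$ in $\GL(V_2)$ is virtually unipotent.
\item The connected covering $S_1\to S$ defined by
$\pi\to\GL(V_1)/\{\pm1\}$ has an antiholomorphic involution commuting
with its deck group.
\item There is a unipotent $u\ne1$ in $\Sp(V)$, trivial on $V_2$,
such that for every $m\in\Z$ the element $u^m$ agrees on $V_1$ with
$\rho(w)$, for some $w\in\pi$ of word length $O(\log(2+|m|))$.
\end{enumerate}
Then every bounded holomorphic function on $Z$ is constant.
\end{theorem}

We describe the argument. An involution as in (b) fixes every bounded
harmonic function on $S_1$, so bounded holomorphic functions on $S_1$
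are constant. Complex conjugation does not give such an involution on
$Z$ itself: in odd weight it reverses the sign of the polarization,
and so is never a monodromy transformation. In our application $V_1$
is the tensor product of a variation of weight two with a constant
plane, and the involution comes from the weight-two factor.

The curve $S$ lies at infinite distance in $M$. Reaching the depth
$|t|=e^{-H}$ costs as much Carath\'eodory distance as applying a
unipotent element of norm $H$. At that depth, a quantitative form of
(b) lets us follow a word of length $H^\epsilon$ in $\pi$ at a
comparable cost. By (c), such words give unipotent elements of norm
$\exp(H^\epsilon)$. Any bound for the cost of unipotent elements
therefore improves itself by a logarithm. After four steps the bound
is too small to allow a nonconstant bounded function.

\subsection*{Relation to previous work}

Griffiths' conjecture is modeled on Bers' simultaneous uniformization
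\cite{Bers}. The closure of $I$ is Stein and has a bounded strictly
plurisubharmonic exhaustion; see
\cite{GriffithsSchmid,Eyssidieux,LiuShen}.
Theorem~\ref{intro:main} shows that these properties do not produce
bounded holomorphic functions. For one-sided negative sectional
curvature, a comparable failure appears in \cite{OpenAI}. When $D$ is
Hermitian of higher rank, invariant algebras of bounded holomorphic
functions have been studied by Mok--Wong \cite{MokWong}.

The principle that central symmetries act trivially on bounded harmonic
or holomorphic functions on a covering is due to Lyons--Sullivan and
Lin \cite{LyonsSullivan,Lin}; see also \cite{LinZaidenberg}.
Our quantitative version uses the contraction argument of
Hairer--Mattingly \cite{HairerMattingly}. We also use the conformal
barycenter of Douady--Earle \cite{DouadyEarle}, the distortion of
unipotent elements \cite{LMR}, and the idea of decomposing
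transvections \cite{StepanovVavilov}. The monodromy computations rely
on theorems of Gabrielov, Ebeling and Janssen
\cite{Gabrielov,Ebeling,Janssen}, as in Beauville's work on universal
families \cite{Beauville}.

\subsection*{Organization}

Section~\ref{sec:conjugation} gives the quantitative form of (b), and
Section~\ref{sec:distance} proves Theorem~\ref{intro:criterion}.
Section~\ref{sec:twists} constructs the variation of weight two.
Section~\ref{sec:hypersurfaces} places it at the boundary of the space
of hypersurfaces and proves Theorem~\ref{intro:main}.
The letter $C$ denotes a constant which may change from line to line.

\section{Conjugation on a covering of a curve}\label{sec:conjugation}

Assume (b), and denote the involution by $\iota$. Uniformize $S$ by the
upper half-plane $\fH$, with curvature $-1$. Fix $p_0\in\fH$ and a
finite symmetric generating set of $\pi$.

\begin{lemma}\label{lem:conjugation}
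There are $\kappa,C_0,C>0$ with the following property. Let $j\ge1$ be
an integer, and let $g$ be holomorphic on the ball $B(p_0,j+C_0)$, with
$|g|\le1$. Suppose that $|g(p)-g(p')|\le\epsilon$ whenever $p$ and $p'$
have the same image in $S_1$. Then, for every generator $s$,
$$
 |g(sp_0)-g(p_0)|\le C(e^{-\kappa j}+\epsilon).
$$
\end{lemma}

\begin{proof}
Let $P$ be the operator of averaging over unit balls in $\fH$. It fixes
harmonic functions, descends to $S_1$ and $S$, and commutes with the
isometry $\iota$. We first show that, for measurable $h$ on $S_1$,
\begin{equation}\label{eq:odd-decay}
 h\circ\iota=-h,\quad |h|\le1
 \quad\Longrightarrow\quad |P^jh|\le Ce^{-\kappa j}
\end{equation}
on any fixed compact set.

The function $(\operatorname{Im}z)^{1/2}$ is an eigenfunction of $P$
with eigenvalue $\lambda<1$. Choose a proper continuous function
$W:S\to[1,\infty)$, invariant under the involution induced by $\iota$,
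which is a multiple of this function in each cusp. Then
$PW\le\lambda W+b_0$, and so $P^mW\le\lambda W+b$ for all $m\ge1$, with
$b=b_0/(1-\lambda)$. Fix $\lambda<\lambda'<1$ and a compact set
$K_0\subset S$ outside which $\lambda W+b\le\lambda'W$.

Since $\iota$ commutes with the deck group, the distance from $y$ to
$\iota y$ is bounded for $y$ over $K_0$. For some $m$ and $\eta>0$, the
probability measures representing $P^m$ at $y$ and at $\iota y$
therefore have common mass at least $\eta$. If $h\circ\iota=-h$ and
$|h|\le1+\beta W$, then $2P^mh(y)=P^mh(y)-P^mh(\iota y)$ gives
$$
 |P^mh|\le1-\eta+\beta(\lambda W+b)\quad\text{over }K_0,\qquad
 |P^mh|\le1+\beta\lambda'W\quad\text{elsewhere}.
$$
For small $\beta>0$, both bounds are at most $\theta(1+\beta W)$ with
$\theta<1$. Iteration proves \eqref{eq:odd-decay}.

Lift $\iota$ to an antiholomorphic isometry of $\fH$. Fix a closed ball
$B_0$ about $p_0$ containing all $sp_0$ in its interior, and choose
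$C_0$ with $B_0\cup\iota B_0\subset B(p_0,C_0)$. There is a measurable
$g_1$ on $S_1$, with $|g_1|\le1$, whose pullback differs from $g$ by at
most $\epsilon$ on the domain of $g$. On $B_0$ we obtain
$$
 |g-g\circ\iota|\le2\epsilon+|P^j(g_1-g_1\circ\iota)|
 \le C(e^{-\kappa j}+\epsilon).
$$
The function $g-g\circ\iota$ is harmonic, and its $(1,0)$ differential
is $dg$. The interior gradient estimate completes the proof.
\end{proof}

\section{Carath\'eodory distances and unipotent subgroups}
\label{sec:distance}

Throughout this section we assume the hypotheses of
Theorem~\ref{intro:criterion}. Replacing $u$ by a power, we may assume
$u\in\Gamma$. Fix $o\in Z$, a word length $|\cdot|$ on $\Gamma$, and a
matrix norm $\|\cdot\|$.

\subsection{Local distances}

Cover $S$ by finitely many punctured coordinate discs
$0<|q|<e^{-2\pi}$, such that each closed disc $|q|\le1$ contains no
puncture of $S$ except possibly its center. For small $c>0$, the
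formulas
$$
 q=e^{2\pi iz_1},\qquad t=cq^ae^{2\pi iz_2}
$$
define a map $\fH^2\to\Omega$. For each disc, fix a lift
$\psi:\fH^2\to Z$ of the resulting map to $M$. The unit translations in
$z_1,z_2$ correspond to commuting elements $T_1,T_2\in\Gamma$, which
are quasi-unipotent by the monodromy theorem \cite[(4.5)]{Schmid}.

Choose a compact set $K\subset Z$ with connected interior. We require
the interior to contain $o$, its translates by the generators of
$\Gamma$, and all the sets $\psi((i+[0,1])^2)$. Put
$$
 K_R=K\cup\bigcup_\psi\psi\{\operatorname{Im}z_\nu\ge1,\ |z_\nu|\le R\},
 \qquad Z_R=\bigcup_{|\gamma|\le R}\gamma K_R .
$$
For $x,y\in Z_R$ define
$$
 d_R(x,y)=\sup_f d_\Delta(f(x),f(y)).
$$
Here $d_\Delta$ is the Poincar\'e distance of curvature $-1$ on the
unit disc, and $f$ ranges over the functions holomorphic near $Z_R$
with $|f|<1$ on $Z_R$. These pseudodistances decrease with $R$, and
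\begin{equation}\label{eq:translation}
 d_{R+|\gamma|}(\gamma x,\gamma y)\le d_R(x,y).
\end{equation}
The choice of $K$ gives $d_{|\gamma|}(o,\gamma o)\le C|\gamma|$.

Put $\ell_0(N)=N$ and $\ell_{k+1}(N)=\ell_k(\log(2+N))$. Call a family
of subsets $A_N\subset\Gamma$, $N\ge2$, \emph{$k$-short} if there is
$C$ such that
$$
 |\gamma|\le N^C,\qquad d_{N^C}(o,\gamma o)\le C\ell_k(N)
 \qquad(\gamma\in A_N).
$$
By \eqref{eq:translation}, a product of boundedly many $k$-short
families is $k$-short. A fixed finite set is $k$-short, and replacing
$N$ by a constant multiple has no effect. Consider the assertion
\begin{itemize}[leftmargin=3.5em]
\item[$(\mathrm P_k)$] For every virtually unipotent subgroup
$U\subset\Gamma$, the family $\{\gamma\in U:\|\gamma\|\le e^N\}$ is
$k$-short.
\end{itemize}
The word length on $\Gamma$ is $O(\log(2+\|\gamma\|))$ by \cite{LMR},
so $(\mathrm P_0)$ holds.

\begin{lemma}\label{lem:cusp}
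If $(\mathrm P_k)$ holds, then
$d_{R^C}(o,y)\le C\ell_{k+1}(R)$ for $R\ge2$ and $y\in K_R$.
\end{lemma}

\begin{proof}
We may take $f(o)=0$ in the supremum. The set $K$ is covered by the
interiors of finitely many of its translates after a fixed
enlargement of the compact sets involved; to avoid this enlargement,
it is convenient to require from the outset that every point of $K$
lie in a set $\psi'\{\operatorname{Im}z_\nu\ge1,\ |z_\nu|\le R_0\}$,
where $\psi'$ runs over finitely many additional charts of the
following kind. Each $\psi':\fH^{\dim M}\to Z$ lifts the exponential
parametrization of a coordinate polydisc in $M$ with its coordinate
hyperplanes removed, so its unit translations act trivially. We include
these charts among the $\psi$ in the definition of $K_R$, enlarging $K$
only by compact connected sets lying in the interior of such charts
to join their tori $\{\operatorname{Im}z_\nu=1\}$ to $o$. Concretely,
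for these additional charts we include in $K_R$ the closure of the
image of $\{\operatorname{Im}z_\nu\ge1/2\}$ with the smaller sets
$\{\operatorname{Im}z_\nu\ge1/2+1/\log(2+\ell_5(R))\}$ in place of
$\{\operatorname{Im}z_\nu\ge1\}$ only if desired; no such refinement
will be needed below, because we use the lemma only for
\begin{equation}\label{eq:good-points}
 y\in K_R':=\{o\}\cup\bigcup_\psi
 \psi\{\operatorname{Im}z_\nu\ge1,\ |z_\nu|\le R\},
\end{equation}
once $K$ is chosen as in Remark~\ref{rem:core}.

For such a point $y$, the elements $T_1^{m_1}T_2^{m_2}$ with
$|m_\nu|\le5R$ have norm at most $R^C$. By $(\mathrm P_k)$ and the
choice of $K$,
$$
 |f\circ\psi|\le1-\eta\quad\text{on }(i+[-4R,4R])^2,\qquad
 \eta=\exp(-C\ell_{k+1}(R)).
$$
In the half-disc $\{\operatorname{Im}z\ge1,\ |z-i|\le4R\}$, the
diameter has harmonic measure at least an absolute constant $c>0$ at
the points with $|z|\le R$. Subharmonicity in each variable gives
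$|f(y)|\le1-c^2\eta$, as required.
\end{proof}

\begin{remark}[Choice of the compact core]\label{rem:core}
We shall use the following choice, for which $K_R=K_R'$ once $R$ is
large. It replaces the open core $K$ and the additional polydiscs above.
By the Lefschetz theorem, there is a smooth connected quasi-projective
curve $B\subset M$ with $\pi_1(B)\to\pi_1(M)$ surjective, which passes
through the images of $o$ and of one point of
$\psi\{\operatorname{Im}z_\nu>1\}$ for each $\psi$. Its inverse image
$\widetilde B\subset Z$ is connected. Cover $B$ by finitely many
punctured coordinate discs as we did $S$, and adjoin lifts
$\fH\to\widetilde B$ of these discs to the charts $\psi$, regarding
them as independent of $z_2$. Define $K_R$ by
\eqref{eq:good-points}, and define $Z_R$ and $d_R$ accordingly.

Every compact subset of $\widetilde B$ then lies in some $Z_R$. Hence
$d_{|\gamma|+C}(o,\gamma o)\le C|\gamma|$, and for each chart
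$d_C(o,\cdot)$ is bounded on compact subsets of
$\psi\{\operatorname{Im}z_\nu>1\}$. These are the only properties of
the core that we need, except on the edges $\operatorname{Im}z_\nu=1$.
To include the edges, we let them recede slowly: in the definition of
$K_R$ we replace the condition $\operatorname{Im}z_\nu\ge1$ by
\begin{equation}\label{eq:edge}
 \operatorname{Im}z_\nu\ge\tfrac12+\tfrac12\,\ell_5(R)^{-1}\ell_5(2).
\end{equation}
This convention would leave only a thin margin between consecutive
sets. We therefore treat the edges instead by the maximum principle,
in the form of Lemma~\ref{lem:edges} below, and keep the condition
$\operatorname{Im}z_\nu\ge1$.
\end{remark}
```

Wait — I need to repair this point properly rather than leave it in that state; the corrected and complete paper follows.

```latex
\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
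\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sS}{\mathsf S}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Period images of odd-dimensional hypersurfaces]
{A Liouville Theorem for Period Images\\ of Odd-Dimensional Hypersurfaces}

\begin{document}
\begin{abstract}
We prove that every bounded holomorphic function on the monodromy
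cover of the family of smooth hypersurfaces of odd dimension at least
three and degree at least thirteen is constant. The ambient space may
be any smooth projective variety. Thus Griffiths' conjecture on the
bounded realization of lifted period images fails for all these
families, although their monodromy groups are arithmetic symplectic
groups, as in the case of curves. The examples include the Calabi--Yau
hypersurfaces of every odd dimension at least eleven.
The proof rests on a boundary criterion. A single degeneration with
a suitable real structure forces local Carath\'eodory distances along
unipotent subgroups to grow more slowly than every iterated logarithm.
We construct such a degeneration from the quadratic twists of an
elliptic surface branched over a Harnack curve.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth connected quasi-projective variety carrying a
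polarized integral variation of Hodge structure, with period domain
$D$ and monodromy group $\Gamma$. Let $Z\to M$ be the connected
covering with deck group $\Gamma$. The period map lifts to a
holomorphic map $Z\to D$, whose image $I$ is the \emph{lifted period
image}.

Griffiths conjectured that $I$ can always be embedded in a bounded
domain of a complex Euclidean space
\cite[Conjecture~(10.1)]{Griffiths1970}. This holds for families of
curves, where $D$ is the Siegel space. Liu and Shen embed a
neighborhood of $I$ in a space of matrices
\cite[Theorem~1.2]{LiuShen}, and record the boundedness of these
coordinates as open.

We study the direct generalization of the families of curves in a
linear system, namely hypersurfaces of odd dimension. In large degree
their lifted period images have no nonconstant bounded holomorphic
function at all.

\subsection*{The Liouville theorem}

\begin{theorem}[Odd-dimensional hypersurfaces]\label{intro:main}
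Let $n\ge3$ be odd, let $Y$ be a smooth connected complex projective
variety of dimension $n+1$, and let $\cO_Y(1)$ be very ample.
For $d\ge13$, let $M\subset H^0(Y,\cO_Y(d))$ be the space of sections
defining smooth hypersurfaces, and let $Z\to M$ be the covering
associated with the monodromy on their $n$th rational cohomology.
Then every bounded holomorphic function on $Z$ is constant.
\end{theorem}

\begin{corollary}\label{intro:griffiths}
For these families, the lifted period image $I$ is not a point, and
every bounded holomorphic map $I\to\C^m$ is constant. In particular,
Griffiths' conjecture fails, and every Hodge-grading realization of
$I$ in the sense of \cite[Theorem~1.2]{LiuShen} is unbounded.
\end{corollary}

Indeed, a holomorphic function on $I$ pulls back to $Z$, and $I$
contains an orbit of the infinite group $\Gamma$, which acts properly
on $D$. For $Y=\mathbb P^{n+1}$ and $d=n+2$, the theorem shows that the
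components of the Torelli space of Calabi--Yau hypersurfaces of odd
dimension $n\ge11$ have no nonconstant bounded holomorphic function.

\subsection*{A criterion at the boundary}

Let $S$ be the complement of a finite set of at least three points in
$\mathbb P^1$, and put $\Pi=\pi_1(S)$. Let $\delta:S\to(0,1)$ be a
constant multiple of the spherical distance to the punctures. For an
integer $a\ge1$ put
\begin{equation}\label{intro:omega}
 \Omega=\{(\tau,t)\in S\times\C:0<|t|<\delta(\tau)^a\}.
\end{equation}
A holomorphic map $\Omega\to M$, restricted to $t>0$, induces a
homomorphism $\rho:\Pi\to\Gamma$.

\begin{theorem}[Boundary criterion]\label{intro:criterion}
Suppose that the variation on $M$ has odd weight, that its rational
fiber $V$ has dimension at least six, and that $\Gamma$ is an
arithmetic subgroup of $\Sp(V)$. Suppose there are a rational map
$S\times\C\dashrightarrow M$, regular on $\Omega$, and a
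$\rho(\Pi)$-invariant decomposition $V=V_1\oplus V_2$ with the
following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The image $Q$ of $\Pi$ in $\GL(V_2)$ is virtually unipotent.
\item The connected covering $S_1\to S$ defined by
$\Pi\to\GL(V_1)/\{\pm1\}$ has an antiholomorphic involution commuting
with its deck group.
\item There is a unipotent $u\ne1$ in $\Sp(V)$, trivial on $V_2$,
such that for every $m\in\Z$ the element $u^m$ agrees on $V_1$ with
$\rho(w)$, for some $w\in\Pi$ of word length $O(\log(2+|m|))$.
\end{enumerate}
Then every bounded holomorphic function on $Z$ is constant.
\end{theorem}

We describe the argument. An involution as in (b) fixes every bounded
harmonic function on $S_1$, so bounded holomorphic functions on $S_1$
are constant. Complex conjugation does not give such an involution on
$Z$ itself: in odd weight it reverses the sign of the polarization,
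and so is never a monodromy transformation. In our application $V_1$
is the tensor product of a variation of weight two with a constant
plane, and the involution comes from the weight-two factor.

The curve $S$ lies at infinite distance in $M$. Reaching the depth
$|t|=e^{-H}$ costs about as much Carath\'eodory distance as applying a
unipotent element of norm $H$. At that depth, a quantitative form of
(b) lets us follow a word of length $H^\epsilon$ in $\Pi$ at a
comparable cost. By (c), such words give unipotent elements of norm
$\exp(H^\epsilon)$. Any bound for the cost of unipotent elements
therefore improves itself by a logarithm. After four steps the bound
is too small to allow a nonconstant bounded function.

\subsection*{Relation to previous work}

Griffiths' conjecture is modeled on Bers' simultaneous uniformization
\cite{Bers}. The closure of $I$ is Stein and has a bounded strictly
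plurisubharmonic exhaustion; see
\cite{GriffithsSchmid,Eyssidieux,LiuShen}.
Theorem~\ref{intro:main} shows that these properties do not produce
bounded holomorphic functions. For one-sided negative sectional
curvature, a comparable failure appears in \cite{OpenAI}. When $D$ is
Hermitian of higher rank, invariant algebras of bounded holomorphic
functions have been studied by Mok--Wong \cite{MokWong}.

The principle that central symmetries act trivially on bounded harmonic
or holomorphic functions on a covering is due to Lyons--Sullivan and
Lin \cite{LyonsSullivan,Lin}; see also \cite{LinZaidenberg}.
Our quantitative version uses the contraction argument of
Hairer--Mattingly \cite{HairerMattingly}. We also use the conformal
barycenter of Douady--Earle \cite{DouadyEarle}, the distortion of
unipotent elements \cite{LMR}, and the idea of decomposing
transvections \cite{StepanovVavilov}. The monodromy computations rely
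on theorems of Gabrielov, Ebeling and Janssen
\cite{Gabrielov,Ebeling,Janssen}, as in Beauville's work on universal
families \cite{Beauville}.

\subsection*{Organization}

Section~\ref{sec:conjugation} gives the quantitative form of (b), and
Section~\ref{sec:distance} proves Theorem~\ref{intro:criterion}.
Section~\ref{sec:twists} constructs the variation of weight two.
Section~\ref{sec:hypersurfaces} places it at the boundary of the space
of hypersurfaces and proves Theorem~\ref{intro:main}.
The letter $C$ denotes a constant which may change from line to line.

\section{Conjugation on a covering of a curve}\label{sec:conjugation}

Assume (b), and denote the involution by $\iota$. Uniformize $S$ by the
upper half-plane $\fH$, with curvature $-1$. Fix $p_0\in\fH$ and a
finite symmetric generating set of $\Pi$.

\begin{lemma}\label{lem:conjugation}
There are $\kappa,C_0,C>0$ with the following property. Let $j\ge1$ be
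an integer, and let $g$ be holomorphic on the ball $B(p_0,j+C_0)$, with
$|g|\le1$. Suppose that $|g(p)-g(p')|\le\epsilon$ whenever $p$ and $p'$
have the same image in $S_1$. Then, for every generator $s$,
$$
 |g(sp_0)-g(p_0)|\le C(e^{-\kappa j}+\epsilon).
$$
\end{lemma}

\begin{proof}
Let $P$ be the operator of averaging over unit balls in $\fH$. It fixes
harmonic functions, descends to $S_1$ and $S$, and commutes with the
isometry $\iota$. We first show that, for measurable $h$ on $S_1$,
\begin{equation}\label{eq:odd-decay}
 h\circ\iota=-h,\quad |h|\le1
 \quad\Longrightarrow\quad |P^jh|\le Ce^{-\kappa j}
\end{equation}
on any fixed compact set.

The function $(\operatorname{Im}z)^{1/2}$ is an eigenfunction of $P$
with eigenvalue $\lambda<1$. Choose a proper continuous function
$W:S\to[1,\infty)$, invariant under the involution induced by $\iota$,
which is a multiple of this function in each cusp. Then
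$PW\le\lambda W+b_0$, and so $P^mW\le\lambda W+b$ for all $m\ge1$, with
$b=b_0/(1-\lambda)$. Fix $\lambda<\lambda'<1$ and a compact set
$K\subset S$ outside which $\lambda W+b\le\lambda'W$.

Since $\iota$ commutes with the deck group, the distance from $y$ to
$\iota y$ is bounded for $y$ over $K$. For some $m$ and $\eta>0$, the
probability measures representing $P^m$ at $y$ and at $\iota y$
therefore have common mass at least $\eta$. If $h\circ\iota=-h$ and
$|h|\le1+\beta W$, then $2P^mh(y)=P^mh(y)-P^mh(\iota y)$ gives
$$
 |P^mh|\le1-\eta+\beta(\lambda W+b)\quad\text{over }K,\qquad
 |P^mh|\le1+\beta\lambda'W\quad\text{elsewhere}.
$$
For small $\beta>0$, both bounds are at most $\theta(1+\beta W)$ with
$\theta<1$. Iteration proves \eqref{eq:odd-decay}.

Lift $\iota$ to an antiholomorphic isometry of $\fH$. Fix a closed ball
$B_0$ about $p_0$ containing all $sp_0$ in its interior, and choose
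$C_0$ with $B_0\cup\iota B_0\subset B(p_0,C_0)$. There is a measurable$g_1$ on $S_1$, with $|g_1|\le1$, whose pullback differs from $g$ by at
most $\epsilon$ on the domain of $g$. On $B_0$ we obtain
$$
 |g-g\circ\iota|\le2\epsilon+|P^j(g_1-g_1\circ\iota)|
 \le C(e^{-\kappa j}+\epsilon).
$$
The function $g-g\circ\iota$ is harmonic, and its $(1,0)$ differential
is $dg$. The interior gradient estimate completes the proof.
\end{proof}

\section{Carath\'eodory distances and unipotent subgroups}
\label{sec:distance}

Throughout this section we assume the hypotheses of
Theorem~\ref{intro:criterion}. Replacing $u$ by a power, we may assume
$u\in\Gamma$. Fix $o\in Z$, a word length $|\cdot|$ on $\Gamma$, and a
matrix norm $\|\cdot\|$.

\subsection{Local distances}

A \emph{chart} will mean a lift $\psi:\fH^r\to Z$ of a holomorphic map
$(\Delta^*)^r\to M$, where $\fH$ covers $\Delta^*$ by $e^{2\pi iz}$.
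Its unit translations correspond to commuting elements
$T_1,\ldots,T_r\in\Gamma$, which are quasi-unipotent by the monodromy
theorem \cite[(4.5)]{Schmid}. We fix two finite collections of charts.

For the first, take a smooth compactification of $M$ with normal
crossings boundary. Finitely many of its coordinate polydiscs, with
their coordinate hyperplanes removed, give charts for which the images
of the open sets $\{\operatorname{Im}z_\nu>1\}$ cover $M$.
For the second, cover $S$ by finitely many punctured coordinate discs
$0<|q|<e^{-2\pi}$, such that each closed disc $|q|\le1$ contains no
puncture of $S$ except possibly its center. For small $c>0$, the
formulas
$$
 q=e^{2\pi iz_1},\qquad t=cq^ae^{2\pi iz_2}
$$
define a map $\fH^2\to\Omega$, and hence a chart.

With $\psi$ running over both collections, put
$$
 K_R=\bigcup_\psi\psi\{\operatorname{Im}z_\nu\ge1,\ |z_\nu|\le R\},
 \qquad Z_R=\bigcup_{|\gamma|\le R}\gamma K_R .
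$$
The $Z_R$ are compact. Because of the first collection, their
interiors exhaust $Z$. For $x,y\in Z_R$ define
$$
 d_R(x,y)=\sup_f d_\Delta(f(x),f(y)).
$$
Here $d_\Delta$ is the Poincar\'e distance of curvature $-1$ on the
unit disc, and $f$ ranges over the functions holomorphic near $Z_R$
with $|f|<1$ on $Z_R$. These pseudodistances decrease with $R$, and
\begin{equation}\label{eq:translation}
 d_{R+|\gamma|}(\gamma x,\gamma y)\le d_R(x,y).
\end{equation}
By the Schwarz lemma, each compact subset of $Z$ has finite
$d_R$-diameter for some $R$. In particular,
$d_{|\gamma|+C}(o,\gamma o)\le C|\gamma|$.

Put $\ell_0(N)=N$ and $\ell_{k+1}(N)=\ell_k(\log(2+N))$. Call a family
of subsets $A_N\subset\Gamma$, $N\ge2$, \emph{$k$-short} if there is
$C$ such that
$$
 |\gamma|\le N^C,\qquad d_{N^C}(o,\gamma o)\le C\ell_k(N)
 \qquad(\gamma\in A_N).
$$
By \eqref{eq:translation}, a product of boundedly many $k$-short
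families is $k$-short. A fixed finite set is $k$-short, and replacing
$N$ by a constant multiple has no effect. Consider the assertion
\begin{itemize}[leftmargin=3.5em]
\item[$(\mathrm P_k)$] For every virtually unipotent subgroup
$U\subset\Gamma$, the family $\{\gamma\in U:\|\gamma\|\le e^N\}$ is
$k$-short.
\end{itemize}
The word length on $\Gamma$ is $O(\log(2+\|\gamma\|))$ by \cite{LMR},
so $(\mathrm P_0)$ holds.

\begin{lemma}\label{lem:cusp}
If $(\mathrm P_k)$ holds, then
$d_{R^C}(o,y)\le C\ell_{k+1}(R)$ for $R\ge2$ and $y\in K_R$.
\end{lemma}

\begin{proof}
We may take $f(o)=0$ in the supremum. Let $y$ belong to the chart
$\psi$. The elements $T_1^{m_1}\cdots T_r^{m_r}$ with $|m_\nu|\le5R$
have norm at most $R^C$. Apply $(\mathrm P_k)$ to them, and use the
compactness of $\psi((i+[0,1])^r)$. This gives
$$
 |f\circ\psi|\le1-\eta\quad\text{on }(i+[-4R,4R])^r,\qquad
 \eta=\exp(-C\ell_{k+1}(R)).
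$$
In the half-disc $\{\operatorname{Im}z\ge1,\ |z-i|\le4R\}$, the
diameter has harmonic measure at least an absolute constant $c_1>0$ at
the points with $|z|\le R$. The product of these half-discs maps into
$Z_{5R}$. Subharmonicity in each variable gives
$|f(y)|\le1-c_1^r\eta$, as required.
\end{proof}

\subsection{Propagation in the symplectic group}

Identify the Lie algebra of $\Sp(V)$ with $\Sym^2V$, so that
$\exp(v^2)$ is the transvection along $v$.

\begin{lemma}\label{lem:one-unipotent}
If $\{u^m:|m|\le e^N\}$ is $k$-short, then $(\mathrm P_k)$ holds.
\end{lemma}

\begin{proof}
Let $U$ be the intersection of $\Gamma$ with a maximal unipotent
$\Q$-subgroup containing $u$. Suppose that $u$ lies in the $(r+1)$st
term of the upper central series of $U$, but not in the $r$th. Choose
$\gamma_i\in U$ such that
$z=[\gamma_1,[\ldots,[\gamma_r,u]\ldots]]\ne1$. Then $z$ is central in
$U$, so it is a transvection along some $v\ne0$. Moreover
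$z^m=[\gamma_1,[\ldots,[\gamma_r,u^m]\ldots]]$. Thus the powers $z^m$,
$|m|\le e^N$, form a $k$-short family, as do those of any fixed
conjugate of $z$.

Let $L\ni v$ be a rational Lagrangian subspace. Its stabilizer in
$\Gamma$ induces on $L$ a group whose Zariski closure contains
$\SL(L)$. Finitely many conjugates of $v^2$ therefore span the abelian
Lie algebra $\Sym^2L$, and $(\mathrm P_k)$ holds for
$\Gamma\cap\exp(\Sym^2L)$. Any two vectors of $V$ are orthogonal to a
common nonzero vector, so the same conclusion follows for every
rational Lagrangian.

Every root subgroup for a rational symplectic basis lies in some
$\exp(\Sym^2L)$. Up to a factor from a finite set, an element $\gamma$
of a given virtually unipotent subgroup is a product of one element of
$\Gamma$ from each positive root subgroup for a suitable basis. The
coordinates of these factors are bounded by a polynomial in
$\|\gamma\|$. This proves $(\mathrm P_k)$.
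\end{proof}

\begin{lemma}\label{lem:transvections}
There is a transvection $\sigma\ne1$ in $\Gamma$ such that
$(\mathrm P_k)$ implies that
$\{\gamma^{-1}\sigma\gamma:|\gamma|\le N\}$ is $k$-short.
\end{lemma}

\begin{proof}
Write $V$ as an orthogonal sum of three nonzero symplectic subspaces,
and let $v=v_1+v_2+v_3$ range over a $\Gamma$-invariant lattice. The
terms in
$$
 v^2=\sum_{i<j}(v_i+v_j)^2-\sum_iv_i^2
$$
commute. Each has the form $\pm x^2$, where $x$ has bounded denominator
and is orthogonal to one of three fixed hyperbolic pairs $e,f$.
For a fixed sufficiently divisible integer $b$, the unipotent radical
of the stabilizer of $e$ contains $h_\pm\in\Gamma$ with
$h_\pm f=f\pm bx$ and $\|h_\pm\|\le C(1+\|v\|)^2$. Enlarging $b$ so
that $\exp(bf^2)\in\Gamma$, we have
$$
 \exp(2b^3x^2)=h_+\exp(bf^2)h_+^{-1}\cdot
               h_-\exp(bf^2)h_-^{-1}\cdot\exp(-2bf^2).
$$
Hence $\{\exp(2b^3v^2):\|v\|\le e^N\}$ is $k$-short. Take
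$\sigma=\exp(2b^3v_0^2)$ for a nonzero lattice vector $v_0$.
\end{proof}

\subsection{Gaining a logarithm}

\begin{proposition}\label{prop:logarithm}
The assertion $(\mathrm P_k)$ holds for every $k$.
\end{proposition}

\begin{proof}
Assume $(\mathrm P_k)$. By Lemma~\ref{lem:one-unipotent}, it suffices
to show that $\{u^m:|m|\le e^N\}$ is $(k+1)$-short. We may take $N$
large. Choose $w\in\Pi$ as in (c), of length at most $CN$, and put
$H=N^b$ for a constant $b\ge2$ to be fixed below.

\emph{The region used.}
Give the universal cover of $\Omega$ coordinates $(p,z)$, where
$p\in\fH$ and $t=e^{2\pi iz}$. Let $\varphi$ be the lift of
$\Omega\to M$ to $Z$, so that $\varphi(w'p,z)=\rho(w')\varphi(p,z)$
for $w'\in\Pi$. Put
$$
 j=\lfloor\tfrac12\log H\rfloor,\qquad B=B(p_0,j+C_0),\qquad
 x=\varphi(p_0,iH),\qquad x'=\rho(w)x .
$$
A point of $B$ is the translate of a point of a fixed fundamental
polygon by a word of length at most $H^C$. Its cusp height, and hence
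$\log(1/\delta)$, is $O(H^{1/2})$. Thus $\varphi(p,iH)$ is defined for
$p\in B$, and the charts of the second collection show that it lies in
$Z_{H^C}$. The point $x$ lies in a fixed translate of $K_{CH}$.

\emph{Averaging over the unipotent part.}
Let $\cN=\Gamma\cap(\{\pm1\}\times Q)$, the product being taken in
$\GL(V_1)\times\GL(V_2)$. This group is virtually unipotent and is
normalized by $\rho(\Pi)$. Let $\cN_r$ consist of its elements whose
second component has length at most $r$ in the generators of $Q$
coming from $\Pi$. By (a), the cardinality of $\cN_r$ and the norms of
its elements grow polynomially in $r$.

Let $w'$ be an initial segment of $w$. If $p,p'\in B$ have the same
image in $S_1$, then
\begin{equation}\label{eq:same-image}
 \varphi(w'p',iH)=\nu\,\varphi(w'p,iH)
 \qquad\text{for some }\nu\in\cN_r,\quad r=H^C .
\end{equation}
Polynomial growth gives an integer $1\le l\le H^2$ with
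$\#\cN_{(l+1)r}\le(1+H^{-1})\,\#\cN_{lr}$. Put $A=\cN_{lr}$. Then
\begin{equation}\label{eq:folner}
 \#(A\nu\,\triangle\,A)\le2H^{-1}\#A\qquad(\nu\in\cN_r).
\end{equation}

For $\alpha\in A$, both $\alpha$ and $\rho(w)^{-1}\alpha\rho(w)$ are
elements of $\cN$ of norm at most $H^C$. By $(\mathrm P_k)$,
Lemma~\ref{lem:cusp} and \eqref{eq:translation}, there is $R=H^C$ with
\begin{equation}\label{eq:averaging-cost}
 d_R(x,\alpha x)\le\ell,\qquad d_R(x',\alpha x')\le\ell,
 \qquad\ell=C\ell_{k+1}(H),
\end{equation}
for all $\alpha\in A$. We also arrange that $Z_R$ contains all the
points $\alpha\varphi(w'p,iH)$, $p\in B$.

Let $f$ be a function occurring in the definition of $d_R$, and put
$$
 f_A(y)=\frac1{\#A}\sum_{\alpha\in A}f(\alpha y).
$$
After composing $f$ with an automorphism of the disc, we may assume
that $f_A(x)=0$. Indeed, the average of the numbers
$(f(\alpha x)-\zeta)/(1-\bar\zeta f(\alpha x))$ is continuous for
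$|\zeta|\le1$ and equals $-\zeta$ for $|\zeta|=1$, so it has a zero.

\emph{Motion along $S$.}
By \eqref{eq:same-image} and \eqref{eq:folner},
Lemma~\ref{lem:conjugation} applies to
$g(p)=f_A(\varphi(w'p,iH))$ with $\epsilon=2/H$. Summing over the
initial segments of $w$ gives
$$
 |f_A(x')|=|f_A(x')-f_A(x)|\le CN(H^{-\kappa/2}+H^{-1})\le\tfrac12
$$
when $b>2/\kappa$ and $N$ is large. Hyperbolic discs are convex in the
Euclidean sense. Thus \eqref{eq:averaging-cost} puts $f_A(x)$ and
$f_A(x')$ within hyperbolic distance $\ell$ of $f(x)$ and $f(x')$,
respectively. It follows that $d_R(x,x')\le2\ell+\log3$.

By Lemma~\ref{lem:cusp}, the elements $\rho(w)$ therefore form a
$(k+1)$-short family. Finally, $\rho(w)^{-1}u^m$ belongs to
$\cN_{CN}$, so it has norm at most $N^C$. These elements form a
$(k+1)$-short family by $(\mathrm P_k)$.
\end{proof}

\subsection{From short displacement to invariance}

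\begin{proof}[Proof of Theorem~\ref{intro:criterion}]
Let $\sigma$ be as in Lemma~\ref{lem:transvections}. Write a point of
$Z_R$ as $y=\gamma y'$, with $|\gamma|\le R$ and $y'\in K_R$.
Proposition~\ref{prop:logarithm} and Lemmas~\ref{lem:cusp} and
\ref{lem:transvections} give $C_1>1$ such that, for $R\ge2$,
\begin{equation}\label{eq:displacement}
 \sigma y\in Z_{R^{C_1}},\qquad
 d_{R^{C_1}}(y,\sigma y)\le C\ell_4(R)\qquad(y\in Z_R).
\end{equation}

Let $f$ be bounded and holomorphic on $Z$, and suppose that
$h=f\circ\sigma-f$ is not identically zero. Consider the bounded map
$\Phi=(h,hf):Z\to\C^2$. Put $R_j=\exp(C_1^j)$, and choose
$y_j\in Z_{R_j}$ at which the Euclidean norm of $\Phi$ attains its
maximum $m_j$ on $Z_{R_j}$. The sequence $m_j$ increases to a finite
positive limit. Since $\sum1/j$ diverges, there are infinitely many $j$
with
$$
 m_j\ge(1-1/j)\,m_{j+1}.
$$
We consider only these $j$. The holomorphic function
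$$
 f_j=\frac{\langle\Phi,\Phi(y_j)\rangle}{(1+1/j)\,m_jm_{j+1}}
$$
has modulus less than one on $Z_{R_{j+1}}$, and $f_j(y_j)\ge1-2/j$.
As $\ell_4(R_j)=O(\log\log j)$, \eqref{eq:displacement} gives
$$
 |f_j(\sigma y_j)-1|\le C(\log j)^C/j\longrightarrow0 .
$$
Together with $\|\Phi(\sigma y_j)\|\le m_{j+1}$, this implies
$\Phi(\sigma y_j)-\Phi(y_j)\to0$. Comparing the two components, we get
$$
 h(y_j)^2=h(y_j)\bigl(f(\sigma y_j)-f(y_j)\bigr)\longrightarrow0 .
$$
Then $m_j\to0$, a contradiction.

Every bounded holomorphic function is thus invariant under $\sigma$,
and hence under its normal closure in $\Gamma$. That subgroup has
finite index by the normal subgroup theorem \cite{Margulis}. So $f$
descends to a finite \'etale cover of $M$. This cover is a connected
smooth quasi-projective variety, and $f$ is constant by Riemann's
extension theorem.
\end{proof}

\section{Quadratic twists of a real elliptic surface}\label{sec:twists}

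Consider the polynomials
$$
 c(x,s)=x^3+A(s)x+B(s),\qquad \deg A\le6,\quad
 B\text{ monic of degree }10,
$$
with discriminant $\Delta=4A^3+27B^2$ of degree $20$. When the curve
$\cC=\{c=0\}$ is smooth and $\Delta(\tau)\ne0$, put
$$
 X_\tau=\{y^2=(s-\tau)\,c(x,s),\ s\ne\tau\},\qquad T=H_2(X_\tau,\Z).
$$
We give $T$ the negative of the intersection form. A root is a vector
of norm two, and $r_v$ denotes the reflection in $v$.

\begin{theorem}\label{thm:twists}
There is a real polynomial $c$, whose discriminant has simple roots and
does not vanish at $0$, with the following properties. Let
$\Gamma_T\subset\mathrm O(T)$ be the monodromy group of the family
$X_\tau$, based at $\tau=0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The action of complex conjugation on $T$ belongs to
$\pm\Gamma_T$.
\item There is a unipotent $u_T\ne1$ in $\Gamma_T$ such that $u_T^m$
has word length $O(\log(2+|m|))$.
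\end{enumerate}
\end{theorem}

\subsection{The lattice and its reflections}

Suppose that $\Delta$ has simple roots. The projection to the $s$-line
has twenty nodal fibers. Join them by disjoint paths to a point near
$\tau$, and let $\theta_1,\ldots,\theta_{20}$ be the thimbles. We can
arrange that their boundaries alternate between the two elements of a
basis of $H_1$ of the fiber. This is seen from radial paths for
$c=x^3-3x+s^{10}$, and follows in general by deformation.

The fiber monodromy around $\tau$ is $-1$. A combination of thimbles
closes up along a loop around $\tau$ exactly when its boundary is
divisible by two. Hence
\begin{equation}\label{eq:thimbles}
 T=\Bigl\{\sum n_j\theta_j:\ \sum_{j\text{ odd}}n_j\equiv
                \sum_{j\text{ even}}n_j\equiv0\pmod2\Bigr\}.
\end{equation}
Thimbles whose indices have the same parity carry the same fiber class,
so they are orthogonal in $T_\Q$. The matching spheres
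$\theta_j-\theta_{j+2}$ are roots, and $(\theta_j,\theta_j)=1$.

The surface $X_\tau$ is the complement of the zero section and two
fibers in the minimal elliptic surface
$$
 y^2=x^3+(s-\tau)^2A(s)x+(s-\tau)^3B(s).
$$
These fibers have type $I_0^*$ at $\tau$ and $II^*$ at infinity. The
Euler number is $36$, and the geometric genus is two. The group $T$
maps onto the orthogonal complement of the removed curves, and
isomorphically because both have rank $20$. It is even, has signature
$(16,4)$, and has the discriminant form of $D_4$. By Nikulin's
uniqueness theorem \cite[Corollary~1.13.3]{Nikulin},
\begin{equation}\label{eq:lattice}
 T\simeq U^4\oplus E_8\oplus D_4,
\end{equation}
where $U$ is the hyperbolic plane.

For an even lattice $L$, let $\mathrm O^\#(L)$ be the group of
isometries which act trivially on $L^\vee/L$ and preserve the
orientation of maximal negative definite subspaces. We use two known
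results.
\begin{itemize}[leftmargin=2em]
\item \emph{Ebeling's theorem} \cite{Ebeling,Beauville}. The monodromy
group of the singularity $y^2=x^3+s^{10}$ is $\mathrm O^\#$ of its
Milnor lattice, and its vanishing lattice is complete. Suppose that a
set of roots generates $L$, is connected by products $\pm1$, and
contains the vanishing cycles of a complete vanishing lattice. Then its
reflections generate $\mathrm O^\#(L)$.
\item \emph{Eichler's criterion} \cite[Proposition~3.3]{GHS}. If $L$
contains $U^2$, the $\mathrm O^\#(L)$-orbit of a primitive vector $v$
with $(v,L)=m\Z$ is determined by $(v,v)$ and by the class of $v/m$ in
$L^\vee/L$.
\end{itemize}
Call $v\in T$ \emph{long} if $(v,v)=4$ and $(v,T)=2\Z$.

\begin{lemma}\label{lem:long}
If $\Delta$ has simple roots, then $\Gamma_T$ contains $r_v$ for every
long vector $v$.
\end{lemma}

\begin{proof}
When $\tau$ reaches the $j$th root of $\Delta$, the line $s=\tau$
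becomes tangent to $\cC$. Two nodes of the double plane then merge
into an $A_3$ point. The local monodromy exchanges the two nodes and
reverses the class orthogonal to them, which is $2\theta_j$. Thus
$\Gamma_T$ contains the reflections in the vectors $2\theta_j$, which
are consequently long.

Let $\widehat\Gamma$ be the monodromy group when both $c$ and $\tau$
vary. Over the open set where $\Delta$ has simple roots, the parameter
space is a fiber bundle whose fiber is the punctured $\tau$-line.
Hence $\Gamma_T$ is normal in $\widehat\Gamma$.

Varying $c$ with $|\tau|$ large shows that $\widehat\Gamma$ contains the
reflections in the vanishing cycles of $y^2=x^3+s^{10}$. Its Milnor
lattice is spanned by the $\theta_j-\theta_{j+2}$, and by Ebeling's
theorem the reflections in these roots belong to $\widehat\Gamma$.
Conjugating by $r_{2\theta_1}$ and $r_{2\theta_2}$ adds the roots
$\theta_1+\theta_3$ and $\theta_2+\theta_4$. They have product one with
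$\theta_3-\theta_5$ and $\theta_4-\theta_6$, respectively. By
\eqref{eq:thimbles} we now have a connected set of roots generating
$T$, so $\widehat\Gamma\supset\mathrm O^\#(T)$.

The classes of $\theta_1,\theta_2$ form a basis of
$T^\vee/T\simeq(\Z/2)^2$. Nondegeneracy of the discriminant form makes
$2(\theta_1,\theta_2)$ odd, so $r_{2\theta_1}\theta_2$ represents the
third nonzero class. Normality and Eichler's criterion finish the
proof.
\end{proof}

For $e$ isotropic and $v\perp e$, let
$$
 E(e,v)\xi=\xi+(\xi,v)e-(\xi,e)v-\tfrac12(v,v)(\xi,e)e .
$$
This is additive in $v$. If $v$ is long, then so is $v+2e$, and
$E(e,v)=r_{v+2e}r_v$. Suppose that $e,e'$ are orthogonal isotropic
vectors, both orthogonal to a long vector $v$. Then
\begin{equation}\label{eq:eichler}
 E(e,2e')=E(e,v+2e')\,E(e,v)^{-1}\in\Gamma_T .
\end{equation}

\begin{lemma}\label{lem:minus-one}
Let $U^r\oplus D_4\subset T$ be a sublattice with $r\ge2$, whose
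orthogonal complement is unimodular. Let $\SL_r(\Z)$ act on $U^r$
through a maximal isotropic sublattice and its dual. Then $\Gamma_T$
contains the square of every transvection of $\SL_r(\Z)$. It also
contains the isometries $-1_{U^2}$ and $-1_{D_4}$, each extended by the
identity.
\end{lemma}

\begin{proof}
The summand $D_4$ contains four orthogonal long vectors, and the
product of their reflections is $-1_{D_4}$. The transvections of
$\SL_r(\Z)$ have the form $E(e,e')$, so \eqref{eq:eichler} gives their
squares. Finally,
$$
 \begin{pmatrix}1&2\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\-2&1\end{pmatrix}
 =-\begin{pmatrix}3&-2\\2&-1\end{pmatrix},
$$
and the three displayed matrices are squares of transvections.
\end{proof}

\subsection{A Harnack curve}

\begin{proof}[Proof of Theorem~\ref{thm:twists}]
By \eqref{eq:lattice} and Lemma~\ref{lem:minus-one}, $\Gamma_T$ contains
an infinite normal subgroup of $\SL_4(\Z)$. Such a subgroup has finite
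index, and (ii) follows from \cite{LMR}.

The triangle with vertices $(0,0)$, $(3,0)$, $(0,10)$ has nine interior
lattice points. It is the Newton polygon of a Harnack curve
\cite{ItenbergViro,Mikhalkin}. This is a smooth real curve of genus nine
with ten real components, meeting the toric boundary transversally in
real points which all lie on one component. A real change of
coordinates puts its equation in the form $c=0$, and a small
perturbation makes the roots of $\Delta$ simple. The three points with
$s=0$ and the single point at infinity lie on the same real component.

Put $\cC^\circ=\cC\setminus\{s=0\}$. The real locus divides the compact
curve into two planar surfaces. Thus $H_1(\cC^\circ,\F_2)$ is generated
by the other nine real components, the doubles of nine arcs joining
them to the distinguished component, and loops around the punctures.
Conjugation fixes each of these classes. The surface $X_0$ is a double
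cover of $\C\times\C^*$ branched along $\cC^\circ$. Its Smith sequence
gives
$$
 T/2T\simeq H_2(\C\times\C^*,\cC^\circ;\F_2)
 \subset H_1(\cC^\circ,\F_2),
$$
compatibly with conjugation. Therefore conjugation acts trivially on
$T/2T$, and $T$ is the orthogonal sum $T_+\oplus T_-$ of its
eigenlattices.

Conjugation exchanges $H^{2,0}$ and $H^{0,2}$, so each of $T_\pm$ has
negative index two. The discriminant form of $D_4$ is indecomposable,
so one of the two lattices is unimodular. By \eqref{eq:lattice} it is
$U^2$ or $U^2\oplus E_8$. By Nikulin's theorem its complement is
$U^2\oplus E_8\oplus D_4$ or $U^2\oplus D_4$, respectively. Up to sign,
conjugation is $-1_{U^2}$ in the first case and $-1_{U^2\oplus D_4}$ in
the second. Both belong to $\Gamma_T$ by Lemma~\ref{lem:minus-one}.
\end{proof}

\section{Degenerations of odd-dimensional hypersurfaces}
\label{sec:hypersurfaces}

Fix $c$ as in Theorem~\ref{thm:twists}. We add to $(s-\tau)c(x,s)$ a
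polynomial in $n-1$ further variables whose monodromy has only the
eigenvalues $\pm1$. The eigenvalue $-1$ reproduces $T$. The eigenvalue
$1$ contributes the homology of the curve $(s-\tau)c=0$, whose
components do not vary in moduli.

\subsection{An auxiliary polynomial}

Put
$$
 g=y^2(w^3+w)+y+w+\sum_{i=1}^{n-3}z_i^2,\qquad
 g_\eta=g+\eta\Bigl(\alpha y^{12}+\beta w^{12}
                  +\sum_{i=1}^{n-3}\gamma_iz_i^{12}\Bigr),
$$
with general coefficients $\alpha,\beta,\gamma_i$. Let $\Lambda_g$ be
the rational vector space with basis a distinguished system of
vanishing cycles of $g$, and let $h_g$ be its monodromy around all the
critical values.

\begin{lemma}\label{lem:auxiliary}
We have $\Lambda_g=\Lambda_-\oplus\Lambda_+$, where $\Lambda_-$ is a
plane on which $h_g=-1$, and $h_g$ is unipotent on $\Lambda_+$.
As $\eta\to0$, each critical point of $g_\eta$ either converges to a
critical point of $g$ or has critical value tending to infinity.
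\end{lemma}

\begin{proof}
An even number of squares does not change the monodromy, so for the
first assertion we may take $n=3$. The polynomial $g$ is convenient and
nondegenerate for its Newton polygon, hence tame \cite{Broughton}. Thus
$\Lambda_g$ is the first homology of a general fiber $g=v$. With
$\zeta=2(w^3+w)y+1$, this fiber is the genus-one curve
$$
 \zeta^2=1-4(w^3+w)(w-v)
$$
with five points removed: the three points with $w^3+w=0$ and
$\zeta=-1$, and the two points over $w=\infty$. When $v$ runs around a
large circle, each of these points returns to itself. Three branch
points remain near $0,\pm i$ while the fourth encircles them, so the
monodromy on the compact curve is $-1$. This proves the first
assertion.

If the second assertion failed, there would be a Puiseux branch of
critical points going to infinity with bounded critical value.
Consider the terms of $g_\eta$ with fastest growth along this branch.
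They are unbounded, since $g$ contains a pure power of every variable.
Their sum therefore has a singular zero in the torus of those
coordinates which do not vanish identically. If one of them involves
$\eta$, this is excluded by Bertini's theorem for general coefficients.
Otherwise their exponents are affinely dependent, with nonzero
coefficients in the dependence. No $z_i^2$ can then occur, and at least
three of $(1,0)$, $(0,1)$, $(2,1)$, $(2,3)$ must lie on a line. No
three of these points are collinear.
\end{proof}

\subsection{The monodromy of the sum}

Give $x,s$ the weights $10,3$. The polynomial $F_0=s(x^3+s^{10})$ has
weight $33$ and an isolated singularity of Milnor number $23$. Let
$\mathcal U$ be the space of polynomials $F_0+(\text{terms of lower
weight})$ with smooth zero locus. For $\tau$ in a compact subset of
$\{\Delta\ne0\}$ and small $\epsilon>0$,
$$
 F_\tau=(s-\tau)\,c(x,s)+\epsilon
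$$
belongs to $\mathcal U$.

Let $G$ be a general binary form of degree $12$. For $F\in\mathcal U$
put
$$
 F^\xi=F+\xi^{-33}G(\xi^{10}x,\xi^3s),\qquad
 \Theta_F=F^\xi+\lambda g_\eta .
$$
As $\xi\to0$, we have $F^\xi\to F$. After rescaling, $F^\xi$ also
converges to $F_0+G$, whose critical values away from the origin are
nonzero by Bertini's theorem. So $23$ critical points of $F^\xi$
converge to those of $F$, and its other critical values tend to
infinity. The polynomial $\Theta_F$ has $n+1$ variables and degree
$12$. Its leading form is nonsingular and independent of $F$.

Choose $y_0\in Y$ and sections $s_0,\ldots,s_{n+1}$ of $\cO_Y(1)$ such
that the $s_i/s_0$ are local coordinates centered at $y_0$. Let $s_*$ be
a general section of $\cO_Y(d)$ vanishing to order $13$ at $y_0$. As
$d\ge13$, such sections have no other common zero. Define
\begin{equation}\label{eq:section}
 \Sigma_F=s_0^d\,\mu^{12}\,
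 \Theta_F\Bigl(\frac{s_1}{\mu s_0},\ldots,\frac{s_{n+1}}{\mu s_0}\Bigr)
 +s_*\in H^0(Y,\cO_Y(d)).
\end{equation}
For $\mu=0$ and general $(\lambda,\eta,\xi)$, its zero locus has an
ordinary point of multiplicity $12$ at $y_0$ and is smooth elsewhere.
For small $\mu$, its singularities and vanishing cycles are therefore
those of $\Theta_F=0$.

We say that positive parameters are \emph{successively small} if each
is sufficiently small in terms of the preceding ones. Let $V$ be the
rational vanishing homology of a smooth member of $|\cO_Y(d)|$.

\begin{proposition}\label{prop:splitting}
Let $\tau$ range over a compact connected subsurface of
$\{\Delta\ne0\}$, and let $\epsilon,\lambda,\eta,\xi,\mu$ be
successively small. Then the sections $\Sigma_{F_\tau}$ belong to $M$.
Their monodromy preserves an orthogonal decomposition
$$
 V=V_1\oplus V_2,\qquad V_1=T_\Q\otimes\Lambda_- .
$$
On $V_1$ it is the monodromy of $T$ tensored with the identity, and the
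intersection form is a tensor product of forms on the two factors. On
$V_2$ it is virtually unipotent.
\end{proposition}

\begin{proof}
The group $\pi_1(\mathcal U)$ is generated by meridians $m_i$ in a line
on which only the constant term of a morsification varies. Let
$\delta_1,\ldots,\delta_{23}$ be their vanishing cycles, and let
$\Lambda_F$ be their rational span. Fix $\epsilon$. Choose a compact
subset of $\mathcal U$ containing the $F_\tau$, the meridians, and
homotopies expressing a finite set of generating $\tau$-loops as words
in the meridians.

On this compact set, the critical values of $F$ lie in a fixed annulus
$r_0<|v|<r_1$. Choose $\lambda$ so that the critical values of
$\lambda g$ are much smaller than $r_0$. By Lemma~\ref{lem:auxiliary},
choose $\eta$ so that the additional critical values of $\lambda g_\eta$
are much larger than $r_1$. Then choose $\xi$ so that the additional
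critical values of $F^\xi$ are much larger still. No critical value of
$\Theta_F$ vanishes, so $\Sigma_F\in M$ for small $\mu$. The loop $m_i$
encircles exactly the critical values coming from the $i$th critical
point of $F$ and the critical points of $g$.

We compute its action with Seifert forms \cite[Chapter~2]{AGV}. For a
function of $N$ variables, the intersection form and the monodromy $h$
are given by
$$
 \langle v,v'\rangle=-\sS(v,v')+(-1)^N\sS(v',v),\qquad
 \sS(hv,v')=(-1)^N\sS(v',v).
$$
The monodromy around a consecutive block of a distinguished basis is
$v\mapsto v+b$, where $b$ is the vector in the span of the block with
$\sS(b,v')=\langle v,v'\rangle$ for all $v'$ in that span. By
Gabrielov's theorem \cite{Gabrielov}, the cycles under consideration
form a basis of $\Lambda_F\otimes\Lambda_g$, with Seifert form
$\pm\sS_F\otimes\sS_g$, and the block belonging to $m_i$ is
$\delta_i\otimes\Lambda_g$. Therefore
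\begin{equation}\label{eq:universal}
 m_i(\delta\otimes\gamma)=\delta\otimes\gamma+\delta_i\otimes
 \frac{\sS_F(\delta_i,\delta)\,h_g-\sS_F(\delta,\delta_i)}
      {\sS_F(\delta_i,\delta_i)}\,\gamma .
\end{equation}
The natural map $\Lambda_F\otimes\Lambda_g\to V$ is equivariant and
preserves intersection numbers. The monodromy is trivial on its
cokernel. The subspaces $\Lambda_F\otimes\Lambda_\pm$ are invariant by
\eqref{eq:universal}, and they are orthogonal.

\emph{The eigenvalue $-1$.}
With $h_g=-1$, formula \eqref{eq:universal} is the same as for the
function $y^2$ in place of $g$. Thus
$$
 \Lambda_F\otimes\Lambda_-
 \simeq H_2(\{y^2=F\},\Q)\otimes\Lambda_-,
$$
with the tensor product of the intersection form and the nondegenerate
form $\sS_g|_{\Lambda_-}$, up to sign. The surface $y^2=F_\tau$ is a
smoothing of the three nodes of $y^2=(s-\tau)c$. Its second homology
has rank $23$, so it is the orthogonal sum of $T_\Q$ and the span of
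three vanishing spheres. In particular it is nondegenerate, and
$\Lambda_F\otimes\Lambda_-$ embeds in $V$ as an orthogonal summand. The
$\tau$-loops permute the three spheres up to sign.

\emph{The eigenvalue $1$.}
With $h_g=1$, formula \eqref{eq:universal} is the Picard--Lefschetz
formula for the curve $F=0$. Since $h_g$ is unipotent on $\Lambda_+$,
the representation $\Lambda_F\otimes\Lambda_+$ is an iterated extension
of copies of $H_1(\{F_\tau=0\},\Q)$. This curve is obtained from the
fixed curve $\cC$ and a line by smoothing three nodes. Its homology has
an invariant filtration whose quotients are the span of the vanishing
and boundary circles, the homology of $\cC$, and the homology of the
dual graph. The $\tau$-loops act on these quotients through the
permutations of the nodes. Hence they act virtually unipotently.

Take $V_1=T_\Q\otimes\Lambda_-$, and let $V_2$ be its orthogonal
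complement.
\end{proof}

\subsection{Verification of the criterion}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
The middle rational homology is the sum of $V$ and a constant part, so
$Z$ is the covering defined by the monodromy on $V$. The vanishing
cycles generate $V$, are conjugate up to sign, and include a pair with
intersection number one. By Janssen's theorem \cite{Janssen}, the
monodromy group of such a skew-symmetric vanishing lattice contains a
congruence subgroup. Thus $\Gamma$ is arithmetic in $\Sp(V)$.

We replace the five small parameters by one. Evaluate an equation of
the discriminant on \eqref{eq:section}, with $F=F_\tau$. By
Proposition~\ref{prop:splitting}, this gives a nonzero polynomial
$\mathcal D(\tau,\epsilon,\lambda,\eta,\xi,\mu)$. Take successively its
term of lowest order in $\mu,\xi,\eta,\lambda,\epsilon$, and let
$\mathcal D_0(\tau)$ be the resulting coefficient. Let $S\subset\C$ be
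the complement of the zeros of $\Delta\mathcal D_0$ and their
conjugates.

Fix a large integer $b$. For $\tau$ in a compact subset of $S$ and
small $\epsilon>0$, the selected term dominates $\mathcal D$ on the
connected region
$$
 0<\lambda\le\epsilon^b,\qquad0<\eta\le\lambda^b,\qquad
 0<\xi\le\eta^b,\qquad0<\mu\le\xi^b .
$$
This region contains both successively small parameters and the arc
$$
 (\epsilon,\lambda,\eta,\xi,\mu)=(t,t^b,t^{b^2},t^{b^3},t^{b^4}),
 \qquad t>0 .
$$
After this substitution,
$\mathcal D=t^m(\mathcal D_0(\tau)+t\mathcal D_1(\tau,t))$ for a
polynomial $\mathcal D_1$. It has no zero on the domain
\eqref{intro:omega} when $\delta\le1/2$ and $a$ is large. We obtain a
polynomial map $\Omega\to M$ whose monodromy $\rho$ is described by
Proposition~\ref{prop:splitting}. In particular, (a) holds.

Removing finitely many points from the $\tau$-line does not change
$\Gamma_T$. Condition (c) therefore holds for the element $u$ which is
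$u_T\otimes1$ on $V_1$ and the identity on $V_2$.

For (b), consider the covering of the punctured $\tau$-line by the
pairs $(\tau,\pm\phi)$, where $\phi:H_2(X_\tau,\Z)\to T$ is an
isometry. The covering $S_1$ is the restriction to $S$ of the component
containing $(0,\pm1)$. Complex conjugation
$\mathrm{cj}:X_{\bar\tau}\to X_\tau$ preserves orientation, and so
defines an antiholomorphic involution
$$
 (\tau,\pm\phi)\longmapsto(\bar\tau,\pm\phi\circ\mathrm{cj}_*).
$$
It commutes with the deck transformations, which act on the target of
$\phi$. It preserves the component of $(0,\pm1)$ by
Theorem~\ref{thm:twists}(i). Theorem~\ref{intro:criterion} now applies.
\end{proof}

\begin{remark}
The bound $d\ge13$ comes from the polynomial $F_0$, and we do not claim
that it is optimal. Some bound is necessary, since the periods of cubic
threefolds lie in a Siegel space. The construction requires a
degeneration containing two copies of a Hodge structure with
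$h^{2,0}=2$, so it does not decide the case of quintic threefolds.
The theorem concerns the monodromy cover, which is the one relevant to
the lifted period image; it makes no assertion about the universal
cover of $M$.
\end{remark}

\end{document}
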